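# Exponential mixing and power-saving counting in Hilbert geometry and for relatively Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a rank-one convex projective manifold we prove that four properties are equivalent: a growth gap at infinity, a power-saving error term in orbit counting, a power-saving error term in the prime geodesic theorem, and exponential mixing. They hold for all closed rank-one manifolds and for all geometrically finite quotients of strictly convex $C^1$ domains. The same method gives exponential mixing and power-saving counting for all torsion-free Zariski dense relatively Anosov groups.

## 1. Introduction

Let $\Omega\subset\mathbb P(V)$ be a properly convex domain with Hilbert metric $d$. Let $\Gamma$ be a discrete torsion-free group of projective automorphisms of $\Omega$, and put $M=\Omega/\Gamma$. The geodesic flow $\varphi^t$ on $T^1M$ runs along projective lines at unit speed. We give $T^1M$ the quotient of the metric $\max_{0\le t\le1}d(v(t),v'(t))$.

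A point of $\partial\Omega$ is *regular* if it has a unique supporting hyperplane and this hyperplane contains no other point of $\overline\Omega$. Equivalently, it is $C^1$ and strongly extremal. A nontrivial element of $\Gamma$, or its closed geodesic, has *rank one* if it translates along a line with regular endpoints [I]. We call $M$ *non-elementary rank-one* if $\Gamma$ contains such an element and is not cyclic. This class contains all non-elementary quotients of strictly convex $C^1$ domains, in particular real hyperbolic manifolds. By [Zi], it also contains every closed $M$ for which $\Omega$ is irreducible and not a higher-rank symmetric domain.

For $E\subset\Gamma$, let $\delta(E)\ge0$ be the critical exponent of $\sum_{\gamma\in E}e^{-s\,d(o,\gamma o)}$, and put $\delta=\delta(\Gamma)\in(0,\infty)$. For compact $K\subset\Omega$, let $\Gamma_K$ be the set of $\gamma$ such that some segment from $K$ to $\gamma K$ meets $\Gamma K$ only in $K\cup\gamma K$. We say that $\Gamma$ has a *gap* if $\delta(\Gamma_K)<\delta$ for some nonempty compact $K$. This is the strong positive recurrence of Schapira–Tapie [ST]; see also [Y, W].

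Zhu [Z] proved mixing and counting asymptotics for strictly convex $C^1$ domains when the Sullivan measure is finite. Blayac and Zhu [B, BZ] extended these results to rank one. Their theorems have no error terms. We determine exactly when exponential error terms hold.

**Theorem A.** *For a non-elementary rank-one manifold $M$, the following are equivalent.*

**(a)** *$\Gamma$ has a gap.*

**(b)** *For some (equivalently, all) $x,y\in\Omega$ there are $c,\epsilon>0$ with*
$$\#\{\gamma\in\Gamma:d(x,\gamma y)\le T\}=ce^{\delta T}+O(e^{(\delta-\epsilon)T}).$$

**(c)** *For every sufficiently large compact subset of $M$, the number of oriented primitive rank-one closed geodesics of length at most $T$ that meet it is $\operatorname{Li}(e^{\delta T})+O(e^{(\delta-\epsilon)T})$ for some $\epsilon>0$.*

**(d)** *The Sullivan measure $m$ is finite, and there is $\epsilon>0$ such that for bounded Lipschitz $f,g$ on $T^1M$ and $t\ge0$,*
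$$\int f\cdot g\circ\varphi^t\,dm=\frac{m(f)m(g)}{\|m\|}+O\big(e^{-\epsilon t}\|f\|_{\rm Lip}\|g\|_{\rm Lip}\big).$$

**Corollary B.** *Statements (a)–(d) hold if the non-elementary rank-one manifold $M$ is closed or convex cocompact. They also hold if $\Omega$ is strictly convex with $C^1$ boundary and $\Gamma$ is non-elementary and geometrically finite, on $\Omega$ or on $\partial\Omega$, in the sense of [CM]. In these cases (c) counts all primitive rank-one closed geodesics.*

For the next result, let $\mathsf G$ be a connected semisimple real algebraic group with Cartan projection $\kappa$. Let $\Theta$ be a nonempty set of simple roots invariant under the opposition involution. Further definitions are recalled in §10.

**Theorem C.** *Let $\Gamma<\mathsf G$ be torsion-free, Zariski dense and relatively $\Theta$-Anosov. Let $\psi$ be a linear combination of the fundamental weights of $\Theta$ that is positive on the limit cone minus the origin. Let $\delta$ be the critical exponent of $\sum e^{-s\psi(\kappa(\gamma))}$. Then there are $c,\epsilon>0$ such that:*

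1. *$\#\{\gamma:\psi(\kappa(\gamma))\le T\}=ce^{\delta T}+O(e^{(\delta-\epsilon)T})$.*
2. *The number of primitive loxodromic conjugacy classes with $\lim_n\psi(\kappa(\gamma^n))/n\le T$ is $\operatorname{Li}(e^{\delta T})+O(e^{(\delta-\epsilon)T})$.*
3. *The $\psi$-translation flow mixes compactly supported Lipschitz functions at rate $e^{-\epsilon t}$ for its Bowen–Margulis–Sullivan measure.*

### Previous results

For geometrically finite hyperbolic manifolds, spectral methods give exponential rates when $\delta$ is large [MO]. For arbitrary $\delta$, the convex cocompact case is due to Naud and Stoyanov [N, St], and the cusped case to Li–Pan [LP]. Khalil [Kh] treats geometrically finite rank-one locally symmetric spaces.

Delarue–Monclair–Sanders and Chow–Sarkar [DMS, CS] proved exponential mixing and exponential prime orbit theorems for Anosov groups. This covers closed strictly convex manifolds. For relatively Anosov groups, mixing and counting without rates are proved in [BCZZ2, KO, CZZZ]. Kim–Oh–Pan [KOP] proved quantitative local mixing for a class of cusped representations of Fuchsian groups, and stated exponential mixing of their translation flows as an expectation. Theorem C confirms it.

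To our knowledge, Corollary B is new for closed rank-one manifolds that are not strictly convex and for general cusped manifolds. The equivalence in Theorem A appears to be new even for real hyperbolic manifolds.

### Method

We construct a free semigroup that captures almost all of $\Gamma$ (§3), adapting Rivera-Letelier's nice sets [R]. The gap is equivalent to exponential tails for its generators (§4), in the spirit of [Y].

We then prove an estimate of Dolgopyat's type [D] (§§5–6). As in [St], we use a metric defined by cylinders. Here the size of a cylinder is its largest cross ratio, and this choice removes any need for conformality or pinching. Large deviations replace the doubling property, as in [TZ, LPS].

The passage to counting follows ideas of [L, PS]. The converse (§9) is an analogue of Kendall's renewal theorem [Ke].

Throughout, $c,C,\epsilon$ denote positive constants that may change.

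## 2. Regular points

Let $\mathcal C$ be an open convex cone over $\Omega$, and let $\mathcal C^*$ be the cone of functionals that are nonnegative on it. Lift $\Gamma$ to matrices of determinant $\pm1$ preserving $\mathcal C$. We use the same letter for a point of $\overline\Omega$ and a lift to $\overline{\mathcal C}$. Brackets around a matrix denote its projective class.

For $x\in\mathcal C$ put $\|v\|_x=\sup_{\phi\in\mathcal C^*\setminus0}|\phi(v)|/\phi(x)$. Then
$$d(x,y)=\tfrac12\log(\|y\|_x\|x\|_y).\tag{2.1}$$
Hence, if $x_n\to z\in\partial\Omega$ and $d(x_n,y_n)$ is bounded, every accumulation point of $y_n$ lies on every supporting hyperplane at $z$. In particular, $y_n\to z$ if $z$ is regular.

For regular $\xi$, let $\phi_\xi\in\mathcal C^*$ define its supporting hyperplane. The open segment from $\xi$ to any other point of $\overline\Omega$ lies in $\Omega$.

**Lemma 2.1.** *Let $o\in\Omega$ and $g_n\in\Gamma$. Suppose $g_no\to z$ and $g_n^{-1}o\to\xi$, with $\xi$ regular. Then $[g_n]\to[z\otimes\phi_\xi]$. In particular, $g_n\to z$ locally uniformly on $\overline\Omega\setminus\{\xi\}$.*

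*Proof.* Let $T$ be a limit point of $g_n/\|g_n\|$. By (2.1), $\|g_n\|\,\|g_n^{-1}o\|\to\infty$, so $T\xi=0$. For $\phi\in\mathcal C^*$, the functional $\phi T\in\mathcal C^*$ vanishes at $\xi$, so it is a multiple of $\phi_\xi$. Thus $T=v\otimes\phi_\xi$, and evaluation at $o$ shows that $v$ represents $z$. ∎

So a rank-one element $a$ has north–south dynamics on $\overline\Omega$, with attracting and repelling points $a^+$ and $a^-$.

**Lemma 2.2.** *The stabilizers of $a^+$ and $a^-$ in $\Gamma$ coincide and are cyclic, and $a^-\notin\Gamma a^+$.*

*Proof.* Suppose $ga^+=a^+$. Rays with a common endpoint stay at bounded distance, so $d(a^nx,ga^nx)$ is bounded for $n\ge0$. By discreteness, $a^{-n}ga^n$ takes some value twice. Thus $g$ commutes with a power of $a$ and fixes $a^-$. The common stabilizer acts freely and properly on the axis, so it is cyclic.

If $ga^+=a^-$, then $gag^{-1}$ fixes $a^-$ and hence $a^+$, so $ga^-=a^+$. Then $g$ reverses the axis and fixes a point of $\Omega$, which is impossible. ∎

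**Lemma 2.3.** *Let $g\in\Gamma$ be biproximal. Let $g^\pm\in\overline{\mathcal C}$ and $\phi_g^\pm\in\mathcal C^*$ be the eigenvectors and eigenfunctionals for its extreme eigenvalues, with $\phi_g^\pm(g^\pm)=0$. If $g^++g^-\in\mathcal C$ and $\phi_g^++\phi_g^-\in\operatorname{int}\mathcal C^*$, then $g$ has rank one.*

*Proof.* If $z\in\overline{\mathcal C}$ and $\phi_g^+(z)=0$, then
$$\|g^{-n}z\|\asymp(\phi_g^++\phi_g^-)(g^{-n}z)=\lambda_{\max}^{-n}\phi_g^-(z),$$
which forces $z\in\mathbb Rg^+$. If $\phi\in\mathcal C^*$ and $\phi(g^+)=0$, then $\|\phi g^n\|\asymp\phi(g^n(g^++g^-))=\lambda_{\min}^n\phi(g^-)$, which forces $\phi\in\mathbb R\phi_g^+$. So $g^+$ is regular, and likewise $g^-$. ∎

## 3. A free semigroup

Fix a rank-one element $a$ and an element $g_*\in\Gamma$ not fixing $a^+$. Put $\xi^+=a^+$ and $\xi^-=g_*a^+$. By Lemma 2.2, $a^-\notin\Gamma\xi^-$, and only the identity fixes both $\xi^+$ and $\xi^-$. The two signs play symmetric roles: to exchange them, replace $a$ by $g_*ag_*^{-1}$.

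Normalize $\phi^\pm=\phi_{\xi^\pm}$ by $\phi^\pm(\xi^\mp)=1$, and take $o=\xi^++\xi^-$. Define
$$\pi(x)=\tfrac12\log\frac{\phi^-(x)}{\phi^+(x)},\qquad H_t^\pm=\{x\in\overline\Omega:\pm\pi(x)>t\}.$$
The function $\pi:\overline\Omega\to[-\infty,\infty]$ is continuous, monotone along segments, and $1$-Lipschitz on $\Omega$. The sets $H^\pm_t$ shrink to $\xi^\pm$ as $t\to\infty$.

Let $N$ be large; we will enlarge it finitely many times. Every segment from $H_N^-$ to $H_N^+$ crosses $\{\pi=0\}$ inside $B(o,1)$. Call $g\ne1$ an *overlap* if $gH_N^\pm\cap H_N^\pm\neq\emptyset$ for both signs. Call an overlap *forward* if $\pi(go)>0$.

**Lemma 3.1.** *For large $N$ the following hold.*

1. *If $g$ is an overlap, exactly one of $g^{\pm1}$ is forward. For $x\in\Omega\cap H_N^-\cap gH_N^-$ and $y\in\Omega\cap H_N^+\cap gH_N^+$,*
$$g\text{ is forward}\iff d(x,o)\le d(x,go)\iff d(y,go)\le d(y,o).$$
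2. *As $N\to\infty$, $g^{\pm1}o\to\xi^\pm$ uniformly over forward $g$.*
3. *For forward $g$, the function $\pi$ is finite with oscillation less than $1$ on $gH_0^+$ and on $g^{-1}H_0^-$.*

*Proof.* Consider $N_n\to\infty$, overlaps $g_n$, and points $x_n,y_n$ as in (1). Then $x_n,g_n^{-1}x_n\to\xi^-$ and $y_n,g_n^{-1}y_n\to\xi^+$. A constant subsequence of $g_n$ would fix both $\xi^\pm$, so $g_n\to\infty$.

The segment $[x_n,y_n]$ contains points $p_n\in B(o,1)$ and $q_n\in B(g_no,1)$. After replacing $(g_n,x_n,y_n)$ by $(g_n^{-1},g_n^{-1}x_n,g_n^{-1}y_n)$ if necessary, $p_n$ precedes $q_n$. The points $q_n\in[p_n,y_n]$ leave every compact subset of $\Omega$, so they tend to $\xi^+$. Hence $g_no\to\xi^+$, and likewise $g_n^{-1}o\to\xi^-$. Also $d(x_n,g_no)-d(x_n,o)$ and $d(y_n,o)-d(y_n,g_no)$ tend to $+\infty$. This proves (1) and (2).

For (3), by symmetry it suffices to show that the oscillation on $g_nH_0^+$ tends to zero along a subsequence. The element $a$ increases $\log(\phi_{a^-}/\phi_{a^+})$ by a positive constant. So there are $k_n\to+\infty$ such that $h_n=a^{-k_n}g_n$ satisfies $h_no\to z\notin\{a^\pm\}$ along a subsequence.

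Put $x_n'=a^{-k_n}x_n$. Then $x_n'\to a^-$ and $h_n^{-1}x_n'\to\xi^-$. Since $a^-\notin\Gamma\xi^-$, we get $h_n\to\infty$. The segments $[x_n',h_no]$ pass at bounded distance from $o$, because $z\ne a^-$. Hence $h_n^{-1}o$ lies at bounded distance from $[h_n^{-1}x_n',o]$, and therefore tends to $\xi^-$. By Lemma 2.1, $h_nH_0^+$ shrinks to $z$.

Finally, $\phi^+a^k$ is proportional to $\phi_{a^+}$, and $\phi^-a^k$ converges projectively to $\phi_{a^-}$. Both $\phi_{a^\pm}$ are positive at $z$. So the oscillation of $\pi\circ a^{k_n}$ on $h_nH_0^+$ tends to zero. ∎

**Proposition 3.2.** *There are open sets $H^\pm_{N+3}\subset U^\pm\subset H^\pm_{N+2}$ with the following property. Put*
$$\Gamma^+=\{g:\ gH^+_{N+1}\subset U^+,\ \ g^{-1}H^-_{N+1}\subset U^-\}.$$
*If $g\ne1$ and $gU^\pm\cap U^\pm\ne\emptyset$ for both signs, then $g$ or $g^{-1}$ lies in $\Gamma^+$. The set $\Gamma^+$ is a semigroup of forward overlaps.*

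*Proof.* Fix $x_0\in\Omega\cap H_N^-$, and let
$$\mathcal F=\{g\ne1:x_0\in gH_N^-,\ d(x_0,go)\ge d(x_0,o)\}.$$
Join $g,g'\in\mathcal F$ by an edge if $gH^+_{N+1}$ meets $g'H^+_{N+1}$. We claim that if $F\subset\mathcal F$ is connected and $g_0\in F$ minimizes $d(x_0,go)$, then
$$\bigcup_{g\in F}gH^+_{N+1}\subset g_0H_N^+.$$

By exhaustion we may assume that $F$ is finite, and induct on its size. The union corresponding to a component of $F\setminus\{g_0\}$ lies in some $g_1H_N^+$ and meets $g_0H^+_{N+1}$. Lemma 3.1(1), with $x=g_0^{-1}x_0$, shows that $g_0^{-1}g_1$ is forward. Lemma 3.1(3) then gives $g_1H_N^+\subset g_0H_N^+$, proving the claim.

Call the union corresponding to a component of $\mathcal F$ a *cluster*. Distinct clusters are disjoint. Let $U^+$ be the union of $H^+_{N+3}$ and all clusters that meet it. Such a cluster lies in $g_0H_N^+$ with $g_0$ forward, hence in $H^+_{N+2}$. For every $g\in\mathcal F$, the set $gH^+_{N+1}$ is either contained in $U^+$ or disjoint from it. Construct $U^-$ symmetrically.

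Now let $g$ be as in the statement, and say it is forward. Since $g^{-1}H_0^-$ meets $U^-$, it lies in $H^-_{N+1}$. Hence $x_0\in gH_N^-$, and $g\in\mathcal F$ by Lemma 3.1(1). Thus $gH^+_{N+1}\subset U^+$. Symmetrically, $g^{-1}H^-_{N+1}\subset U^-$.

Clearly $\Gamma^+$ is a semigroup not containing $1$. If $g\in\Gamma^+$ were not forward, the last paragraph would give $g^{-1}\in\Gamma^+$, a contradiction. ∎

Write $g<h$ if $g^{-1}h\in\Gamma^+$. Call $g$ a *gate* of $(x,y)\in\overline\Omega^2$ if $x\in gU^-$ and $y\in gU^+$. By Proposition 3.2, the gates of $(x,y)$ are totally ordered, and an element between two gates is a gate. For each gate $g$, the segment $[x,y]$ crosses $g\{\pi=0\}$ inside $B(go,1)$. By Lemma 3.1(3), these crossings occur in the order of the gates.

Let $\mathrm n(x,y)$ be the number of gates, which is finite for $x,y\in\Omega$. For points of $\Omega$ we have
$$|\mathrm n(x,y)-\mathrm n(x',y')|\le d(x,x')+d(y,y')+2.\tag{3.1}$$
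If $[x',y']\subset\Omega$ is an oriented subsegment of $[x,y]\subset\overline\Omega$, then
$$\mathrm n(x',y')\le\mathrm n(x,y)+2.\tag{3.2}$$
Indeed, let $h$ be the last gate. Moving the final endpoint by at most $1$, or prolonging the segment, leaves that endpoint in $hH^+_{N+1}$. This set lies in $gU^+$ for every $g<h$, so at most one gate is lost. The initial endpoint is treated in the same way.

Put
$$E_k=\{\gamma:\mathrm n(o,\gamma o)\le k\},\qquad S=\Gamma^+\setminus\Gamma^+\Gamma^+,\qquad S^*=\Gamma^+\cup\{1\}.$$

**Proposition 3.3.**

1. *$S^*$ is the free monoid on $S$. If $\#w$ denotes the number of letters of $w$, then $\mathrm n(o,wo)=\#w+O(1)$.*
2. *There are subsets $P,Q$ of some $E_k$ such that $(p,w,q)\mapsto pwq$ is a bijection $P\times S^*\times Q\to\Gamma\setminus E_0$. The first and last gates of $(o,pwqo)$ are $p$ and $pw$.*
3. *Elements of $\Gamma^+$ have rank one. Primitive words, up to cyclic permutation, correspond bijectively to oriented primitive rank-one closed geodesics whose axis has a gate.*
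4. *$\Gamma=F\Gamma^+F$ for a finite set $F$.*

*Proof.* (1) and (2). Take $x\in U^-\cap\Omega$ and $y\in U^+\cap\Omega$. The elements between $1$ and $w\in\Gamma^+$ are gates of $(x,wy)$, so they form a finite chain. This gives existence and uniqueness of the factorization into letters.

Put $U_0^\pm=U^\pm\setminus\bigcup_{\alpha\in S}\alpha^{\pm1}U^\pm$. A gate $g$ of a pair $(x,y)$ is the first one exactly when $x\in gU_0^-$, and the last one exactly when $y\in gU_0^+$. This gives the bijection, with $P=\{p:p^{-1}o\in U_0^-\}$ and $Q=\{q:qo\in U_0^+\}$. It also shows that there are points $x_1\in U_0^-\cap\Omega$ and $y_1\in U_0^+\cap\Omega$, and that
$$\mathrm n(x_1,wy_1)=\#w+1,\qquad \mathrm n(o,py_1)=\mathrm n(x_1,qo)=1.$$
Now apply (3.1).

(3) By Lemmas 2.1 and 3.1(2), $[w^{\pm1}]$ is uniformly close to $[\xi^\pm\otimes\phi^\mp]$ for $w\in\Gamma^+$. So Lemma 2.3 applies for large $N$. Moreover $w^\pm\in w^{\pm1}\overline{U^\pm}\subset U^\pm$. Thus all $w^n$ are gates of the axis, and every gate lies between two consecutive ones. So the gates are the elements $w^nu$ with $u$ a prefix of $w$.

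Conversely, let $g$ be a gate of the axis of a rank-one element $\gamma$. Then $\gamma g$ is a later gate, so $g^{-1}\gamma g\in\Gamma^+$. It follows that the conjugates of $w$ in $\Gamma^+$ are its cyclic permutations, and that every root of $w$ lies in $\Gamma^+$. This proves (3).

(4) Given a sequence $\gamma_n\to\infty$, it suffices to find $f_1,f_2$ with $f_1\gamma_nf_2\in\Gamma^+$ infinitely often. Pass to a subsequence with $\gamma_n^{\pm1}o\to z^\pm$. Let $C^\pm$ be the intersection of $\overline\Omega$ with a supporting hyperplane at $z^\pm$.

The set $C^+$ contains at most one regular point, so $C^+$ or $g_*C^+$ misses $a^-$. Applying a power of $a$, we get $f_1$ with $f_1C^+\subset U^+$. Likewise there is $f_2$ with $f_2^{-1}C^-\subset U^-$. For every $x\in\Omega$, the elements $g_n=f_1\gamma_nf_2$ eventually satisfy $g_n^{\pm1}x\in U^\pm$. So $g_n$ or $g_n^{-1}$ lies in $\Gamma^+$. Taking $x\in U^-$ excludes the second case. ∎

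By (4), $\Gamma^+$ grows exponentially, so $S$ has at least two letters.

## 4. Length functions and the gap

To prove Theorems A and C together, we allow more general lengths. A *length function* is
$$|\gamma|=\sum_i\psi_i\log\|\rho_i(\gamma)\|.$$
Here the sum is finite, $\psi_i\in\mathbb R$, the $\rho_i:\Gamma\to\mathrm{SL}^\pm(V_i)$ are representations, and the norms on $\operatorname{End}(V_i)$ are arbitrary. We require three properties.

- **(L1)** There are rank-one operators $T_i$ of nonzero trace such that $[\rho_i(g_n)]\to[T_i]$ whenever $g_n^{\pm1}o\to\xi^\pm$.
- **(L2)** For compact $K\subset\Omega$, if a segment from $K$ to $ghK$ meets $gK$, then $\|\rho_i(gh)\|\asymp_K\|\rho_i(g)\|\,\|\rho_i(h)\|$.
- **(L3)** $\log\|\rho_i(\gamma)\|\le C|\gamma|+C$, and $\sum e^{-s|\gamma|}$ converges for large $s$.

From now on $\delta(E)$, $\delta$ and the gap refer to $|\cdot|$. We call $\Gamma$ *divergent* if $\sum e^{-\delta|\gamma|}=\infty$. Put $\ell(\gamma)=\lim|\gamma^n|/n$.

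The *Hilbert length* $|\gamma|=d(x,\gamma y)$ is a length function. Indeed, by (2.1) it equals $\frac12\log\|\operatorname{Ad}\gamma\|$, where $\operatorname{Ad}\gamma$ maps $\operatorname{End}(V)$ with the operator norm of $\|\cdot\|_y$ to $\operatorname{End}(V)$ with that of $\|\cdot\|_x$. Write $\langle X,Y\rangle=\operatorname{tr}XY$ and $X_\xi=\xi\otimes\phi_\xi$. Then $\langle X_\xi,X_\eta\rangle>0$ for distinct regular points. Lemma 2.1 gives (L1) with $T=\langle X_{\xi^-},\cdot\rangle X_{\xi^+}$. The triangle inequality gives (L2), and (L3) is clear.

By (L2), $|uw|=|u|+|w|+O(1)$ on $S^*$. By (3.1) and Proposition 3.3, every $\gamma\in E_k$ can be written as
$$\gamma=f\alpha_1\cdots\alpha_jf',\qquad j=O_k(1),\qquad|\gamma|=\sum_l|\alpha_l|+O_k(1),\tag{4.1}$$
with $f,f'\in F$ and $\alpha_l\in S$.

**Proposition 4.1.** *For every $k$, $\sum_{\gamma\in E_k}e^{-\delta|\gamma|}<\infty$. Moreover, the following are equivalent: $\Gamma$ has a gap; $\delta(S)<\delta$; $\delta(E_k)<\delta$ for all $k$.*

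*Proof.* For $\sigma>\delta$, freeness gives
$$\sum_{n\ge1}\Big(\sum_{\alpha\in S}e^{-\sigma(|\alpha|+C)}\Big)^n\le\sum_{w\in\Gamma^+}e^{-\sigma|w|}<\infty.$$
So the inner sum is less than $1$. Let $\sigma\downarrow\delta$ and use (4.1) to get the first assertion.

The last two conditions are equivalent by (4.1). They imply a gap: if $K$ is the closed unit ball about $o$, a segment as in the definition of $\Gamma_K$ has boundedly many gates, so $\Gamma_K$ lies in some $E_k$.

Conversely, suppose $\delta(\Gamma_K)<\delta$. Let $E$ be the set of $\gamma$ such that some segment from $K$ to $\gamma K$ is an oriented subsegment of a segment with at most $k$ gates. Choose $k$ so large that $S\subset E$. By (3.1) and (3.2), $E$ lies in some $E_{k'}$. Hence
$$e_n=e^{-\delta n}\#\{\gamma\in E:n\le|\gamma|<n+1\}\longrightarrow0.$$

Let $n,m$ be large, and let $\gamma$ be counted by $e_{n+m}$. Follow its segment from one translate of $K$ to the next. This gives $1=g_0,\dots,g_J=\gamma$ with $g_{l-1}^{-1}g_l\in\Gamma_K$, such that the segment visits the sets $g_lK$ in order. Cut at the first $l$ with $|g_l|>n$. We obtain $\gamma=\gamma_1\gamma_2\gamma_3$ with $\gamma_1=g_{l-1}\in E$, $\gamma_2\in\Gamma_K$ and $\gamma_3=g_l^{-1}\gamma\in E$. By (L2),
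$$|\gamma_1|\le n,\qquad|\gamma_3|\le m+C,\qquad|\gamma_1|+|\gamma_2|+|\gamma_3|\le n+m+C.$$
Since $\delta(\Gamma_K)<\delta$, there is $\theta_1<1$ such that
$$e_{n+m}\le\epsilon_m\sum_{i\ge0}\theta_1^ie_{n-i},\qquad\epsilon_m=C\sum_{j\ge-C}\theta_1^je_{m-j}\longrightarrow0.$$
Fix $m$ with $\epsilon_m<1-\theta_1$. Then choose $\theta_2\in(\theta_1,1)$ with $\epsilon_m\sum_{i\ge0}(\theta_1/\theta_2)^i\le\theta_2^m$. Induction gives $e_n=O(\theta_2^n)$, so $\delta(S)<\delta$. ∎

## 5. Cross ratios

Choose a basis of $V_i$ in which all entries of $T_i$ are equal. For large $N$ and $w\in\Gamma^+$, one of $\pm\rho_i(w)$ has positive entries, all within a factor $2$ of each other. Call it $A_i(w)$. Put $A_i(1)=I$ and $\hat A_i=A_i/\|A_i\|$.

By Birkhoff's theorem, each letter contracts the Hilbert metric of the positive orthant by a fixed factor $\theta<1$. So the first $m$ letters of $w$ determine the directions of the columns of $A_i(w)$ up to $O(\theta^m)$. The last $m$ letters do the same for the rows.

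Let $\mathcal H$ be the Banach algebra of bounded functions $\Phi$ on $S^*$ such that $|\Phi(w)-\Phi(w')|\le C\theta^m$ whenever $w,w'$ share their first $m$ and their last $m$ letters. By the previous paragraph,
$$\text{the entries of }\hat A_i\text{ belong to }\mathcal H.\tag{5.1}$$

Let $\Sigma=S^{\mathbb N}$, and let $\Sigma_w$ be the set of sequences with prefix $w$. A sequence $\omega\in\Sigma$ determines a positive limiting column $x_i(\omega)$. A left-infinite sequence $\zeta$ determines a positive limiting unit row $y_i(\zeta)$. Fix $\zeta_0$ and $\omega_0$, and normalize by $y_i(\zeta_0)x_i(\omega)=1$. Set
$$r_w(\omega)=\sum_i\psi_i\log\big(y_i(\zeta_0)A_i(w)x_i(\omega)\big),\qquad r(w)=r_w(\omega_0).$$
Then $r_{uw}(\omega)=r_u(w\omega)+r_w(\omega)$ and $r_w(www\cdots)=\ell(w)$. Also $r_w=|w|+O(1)$, with a constant independent of $N$. We may therefore assume $|\alpha|\ge1$ and $r_\alpha\ge1$ for all letters. By (5.1), the functions $r(w)-|w|$ and $\ell(w)-|w|$ belong to $\mathcal H$.

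Write $x=x_i(\omega)$, $x'=x_i(\omega')$, $y=y_i(\zeta)$, $y'=y_i(\zeta')$, and define
$$\operatorname{cr}_i(\zeta,\zeta';\omega,\omega')=\log\frac{(yx)(y'x')}{(yx')(y'x)},\qquad\operatorname{cr}=\sum_i\psi_i\operatorname{cr}_i.$$
The size of a word is
$$\Delta(w)=\sum_i|\psi_i|\Delta_i(w),\qquad\Delta_i(w)=\sup_{\zeta,\zeta',\omega,\omega'}|\operatorname{cr}_i(\zeta,\zeta';w\omega,w\omega')|.$$
We have $\operatorname{cr}_i(\zeta,\zeta';w\omega,w\omega')=\operatorname{cr}_i(\zeta w,\zeta'w;\omega,\omega')$, so $\Delta(uwv)\le\Delta(w)$. Since $r_u(\omega)-r_u(\omega')=\operatorname{cr}(\zeta_0u,\zeta_0;\omega,\omega')$,
$$|r_u(\omega)-r_u(\omega')|\le\Delta(w)\qquad(\omega,\omega'\in\Sigma_w).\tag{5.2}$$

Let $V_i'$ be the span of the $x_i(\omega)$, modulo the subspace killed by all $y_i(\zeta)$. Each $\hat A_i(w)$ induces an invertible map $\hat A_i'(w)$ of $V_i'$. We have
$$e^{\operatorname{cr}_i(\zeta,\zeta';w\omega,w\omega')}-1=\frac{(y\wedge y')\,\Lambda^2\hat A_i'(w)\,(x\wedge x')}{(y\hat A_i(w)x')(y'\hat A_i(w)x)}.\tag{5.3}$$
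The denominator is $\asymp1$, and $\operatorname{cr}_i$ is bounded. Finitely many $x$ and $y$ span $V_i'$ and its dual. Hence $\Delta_i(w)\asymp\|\Lambda^2\hat A_i'(w)\|$, and *the supremum defining $\Delta_i(w)$ is attained, up to a constant factor, on a finite set of quadruples independent of $w$.*

Now use submultiplicativity of the norm, the bound $\Delta_i(u)\le C\theta^{\#u}$, and the bound $\|A_i(u)^{\pm1}\|\le Ce^{C|u|}$ from (L3). They give
$$C^{-1}e^{-C(|u|+|v|)}\Delta(w)\le\Delta(uwv)\le C\theta^{\#u+\#v}\Delta(w).\tag{5.4}$$

Call the length function *nondegenerate* if there are $c>0$ and a finite set of quadruples over which
$$\max|\operatorname{cr}(\zeta,\zeta';w\omega,w\omega')|\ge c\,\Delta(w)>0\quad\text{for all }w\in S^*.$$

**Lemma 5.1.** *The Hilbert length is nondegenerate.*

*Proof.* There is only one representation, so by (5.3) it suffices to show $\dim V_1'\ge2$. Take distinct letters $\alpha,\beta$. They do not commute, so $\alpha^+\ne\beta^+$ and $\alpha^-\ne\beta^-$ by Lemma 2.2.

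The span of the $x(\omega)$ contains the attracting eigenvectors $X_{\alpha^+}$ and $X_{\beta^+}$. It is invariant under $\operatorname{Ad}\alpha$, hence under its inverse. Since $\operatorname{Ad}(\alpha^{-n})X_{\beta^+}\to X_{\alpha^-}$ projectively, it also contains $X_{\alpha^-}$. Similarly, the span of the $y(\zeta)$ contains both $\langle X_{\alpha^\pm},\cdot\rangle$. The Gram matrix of $X_{\alpha^+},X_{\alpha^-}$ has zero diagonal and positive off-diagonal entries, so it has rank two. ∎

**Lemma 5.2.** *For a nondegenerate length function there is $c_0>0$ with the following property. For every large $k$ there is a finite set $Y_k\subset S^k$ such that, for each $w$, some $u,u',v,v'\in Y_k$ satisfy*
$$|r_u(\omega)-r_{u'}(\omega)-r_u(\omega')+r_{u'}(\omega')|\ge c_0\Delta(w)\qquad(\omega\in\Sigma_{wv},\ \omega'\in\Sigma_{wv'}).$$

*Proof.* Take a maximizing quadruple for $w$ from the finite set. Let $u,u'$ be the last $k$ letters of its left-infinite sequences, and $v,v'$ the first $k$ letters of the other two. The expression to be bounded is $\operatorname{cr}(\zeta_0u,\zeta_0u';\omega,\omega')$. The cross ratio is an additive cocycle in each pair of variables. So by (5.4), each of the four substitutions changes it by at most $C\theta^k\Delta(w)$. ∎

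## 6. Oscillatory sums

Let $\mathcal B$ be the space of bounded functions on $\Sigma$ that are Lipschitz for the metric $\theta^{\text{length of common prefix}}$. Put
$$L_sf(\omega)=\sum_{\alpha\in S}e^{-sr_\alpha(\omega)}f(\alpha\omega).$$
The potential of $L_\delta$ is summable by Proposition 4.1, and Hölder by (5.2) and (5.4). So the Ruelle–Perron–Frobenius theorem for countable full shifts applies [MU, Chapter 2]. It says that $L_\delta$ has a simple leading eigenvalue $\lambda_0>0$ and a spectral gap on $\mathcal B$. There are an eigenfunction $h\asymp1$ and an eigenprobability $\nu$, with $\nu(h)=1$.

We have $\sum_{w\in S^n}e^{-\sigma|w|}\asymp L_\sigma^n1$, and $\delta(\Gamma^+)=\delta$. Continuity of the leading eigenvalue as $\sigma\downarrow\delta$ gives $\lambda_0\le1$. By Proposition 3.3(4), equality holds exactly when $\Gamma$ is divergent. A gap forces $\lambda_0=1$, since otherwise the series over $\Gamma^+$ would converge for some $\sigma<\delta$. When $\lambda_0=1$,
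$$\nu(\Sigma_w)\asymp e^{-\delta|w|},\qquad\nu(\Sigma_{wv})/\nu(\Sigma_w)\asymp e^{-\delta|v|}.\tag{6.1}$$

**Proposition 6.1.** *Assume nondegeneracy and a gap. For each $b_0>0$ there are $\epsilon,c,C>0$ such that*
$$\|L_s^n(e^{-sr_{u_0}})\|_\infty\le Ce^{-cn}e^{-\sigma|u_0|}$$
*whenever $u_0\in S^*$, $s=\sigma+ib$, $|\sigma-\delta|\le\epsilon$, $|b|\ge b_0$ and $n\ge C\log(2+|b|)$.*

*Proof.* Fix $B\ge1$ with $|s|\le B|b|$ in this range. Put $D(\omega,\omega')=|b|\Delta(w)$, where $w$ is the longest common prefix. Fix a positive $D_1<\min(1/(4B),b_0\Delta(1))$.

A *window* is a word $w$ with $|b|\Delta(w)\le D_1$ such that no proper prefix has this property. Windows are nonempty and have $O(\log(2+|b|))$ letters. Their cylinders partition $\Sigma$. Call a window *good* if its last letter $\alpha$ has $|\alpha|\le R$. By (5.4), a good window satisfies $|b|\Delta(w)\ge D_2$ for some $D_2=D_2(R)>0$.

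The constants $k,R,c_1,\epsilon$ below are chosen in this order, independently of $s$ and $u_0$.

*Step 1: majorants.* Call $(f,H)$ *admissible* if $H$ is positive and bounded, $|f|\le H$, and
$$|f(\omega)-f(\omega')|,\ \ |H(\omega)-H(\omega')|\le8B\,D(\omega,\omega')H(\omega)\quad\text{whenever }D(\omega,\omega')\le D_1.$$
By (5.2), $(f_0,H_0)=(e^{-sr_{u_0}},e^{-\sigma r_{u_0}})$ is admissible.

For $u\in S^k$ put $f_u(\omega)=e^{-sr_u(\omega)}f(u\omega)$ and $H_u(\omega)=e^{-\sigma r_u(\omega)}H(u\omega)$. Prefixing by $u$ contracts $D$ by a factor $\epsilon_k=C\theta^k$, and we require $\epsilon_k\le1/16$. If $(f,H)$ is admissible, then (5.2) shows that $(f_u,H_u)$ satisfies the same inequalities with $8B$ replaced by $2B+16B\epsilon_k\le3B$.

*Step 2: cancellation.* Let $(f,H)$ be admissible and let $w$ be a good window. Put $\varrho=|b|\Delta(w)$, and take $u,u',v,v'$ from Lemma 5.2. Each of $H_u,H_{u'}$ varies by a factor at most $2$ on $\Sigma_w$. After exchanging $u$ and $u'$ if necessary, $H_u\le4H_{u'}$ there. We claim that, for small $c_1\le1/8$,
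$$|f_u+f_{u'}|\le(1-c_1)H_u+H_{u'}\tag{6.2}$$
throughout $\Sigma_{wv}$ or throughout $\Sigma_{wv'}$.

Suppose (6.2) fails at $\omega\in\Sigma_{wv}$ and at $\omega'\in\Sigma_{wv'}$. At both points,
$$|f_u|\ge H_u/2,\qquad|f_{u'}|\ge H_{u'}/2,\qquad|f_u|+|f_{u'}|-|f_u+f_{u'}|\le8c_1\min(|f_u|,|f_{u'}|).$$
So the angle between $f_u$ and $f_{u'}$ is $O(\sqrt{c_1})$ at both points. By admissibility, the arguments of $f(u\,\cdot)$ and $f(u'\,\cdot)$ change by $O(B\epsilon_k\varrho)$ from $\omega$ to $\omega'$. Therefore
$$b\big(r_u(\omega)-r_{u'}(\omega)-r_u(\omega')+r_{u'}(\omega')\big)$$
lies within $O(\sqrt{c_1}+B\epsilon_k\varrho)$ of $2\pi\mathbb Z$, with an absolute implied constant. But its absolute value lies between $c_0\varrho$ and $2\varrho\le1$. This is impossible if $k$ is large in terms of $B/c_0$ and $c_1$ is small in terms of $c_0D_2$. The claim follows.

Write $u_w=u$, and let $v_w\in\{v,v'\}$ be a choice for which (6.2) holds.

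*Step 3: iteration.* Let $\chi=1-c_1$ on the cylinders $\Sigma_{u_wwv_w}$, for $w$ good, and let $\chi=1$ elsewhere. Set
$$f'=L_s^kf,\qquad H'=L_\sigma^k(\chi H),\qquad\mathcal G=\bigcup_{w\text{ good}}\Sigma_{wv_w}.$$
By (6.2), $|f'|\le H'$.

If $\chi(u\omega)\ne\chi(u\omega')$ for some $u\in S^k$, then exactly one of $\omega,\omega'$ lies in some $\Sigma_{wv_w}$. In that case $D(\omega,\omega')\ge|b|\Delta(wv_w)\ge D_3$, where $D_3=D_3(k,R)>0$. Require $c_1\le D_3$. By Step 1, the increments of $f'$ and $H'$ are at most $(3B+1)D\,L_\sigma^kH\le8BD\,H'$. So $(f',H')$ is admissible.

Put $\sigma'=2\sigma-\delta$. By the gap, $L_{\sigma'}h\le e^{\epsilon'}h$, where $\epsilon'\to0$ as $\epsilon\to0$. Since $Y_k$ is finite, Cauchy–Schwarz gives
$$H'^2\le L_{\sigma'}^k(\chi^2h)\,L_\delta^k(H^2/h)\le e^{k\epsilon'}(1-c_2\mathbf 1_{\mathcal G})\,h\,L_\delta^k(H^2/h),$$
with $c_2\in(0,1)$ independent of small $\epsilon$.

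Starting from $(f_0,H_0)$, iterate $J=\lfloor n/(2k)\rfloor$ times. This produces sets $\mathcal G_1,\dots,\mathcal G_J$ and a final majorant $H_J$. Let $\mathcal N(\omega)$ be the number of $j\le J$ with $\omega_{jk+1}\omega_{jk+2}\cdots\in\mathcal G_j$. Because $n\ge C\log(2+|b|)$, this number depends only on the first $n$ letters. One more application of Cauchy–Schwarz, followed by (6.1), gives
$$|L_s^nf_0|^2\le(L_\sigma^{n-kJ}H_J)^2\le e^{n\epsilon'}h\,L_\delta^n\big((1-c_2)^{\mathcal N}H_0^2/h\big)\le Ce^{n\epsilon'-2\sigma|u_0|}\int(1-c_2)^{\mathcal N}d\nu.\tag{6.3}$$

*Step 4: good windows are frequent.* For $j\le J$, let $m_j\le n$ be the position at which the window starting at position $jk+1$ ends. If $m_j=m$, then (5.4) gives
$$D_1<|b|\Delta(\omega_{jk+1}\cdots\omega_{m-1})\le CD_1e^{C|\omega_m|}.$$
For fixed $m$, the middle term at least doubles each time $j$ increases. So at most $C_1|\omega_m|$ indices $j$ have $m_j=m$. The number of $j$ whose window is not good is therefore at most $C_1W$, where
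$$W=\sum_{m\le n}|\omega_m|\,\mathbf 1_{|\omega_m|>R}.$$

Fix $0<\epsilon_0<\delta-\delta(S)$. By (6.1) and successive conditioning,
$$\int e^{\epsilon_0W}d\nu\le\Big(1+C\sum_{|\alpha|>R}e^{(\epsilon_0-\delta)|\alpha|}\Big)^n.$$
By Markov's inequality we can choose $R$, in terms of $k$, so that $\nu(C_1W\ge J/2)\le Ce^{-cn}$. Outside this event, at least $J/2$ indices have good windows. These windows end at no fewer than $J/(2C_1R)$ distinct positions.

Read $\omega$ from left to right, and select greedily such positions at least $k$ apart. These are stopping times. Outside the exceptional event there are at least $c_3n$ of them. At each one, take the least $j$ whose window $w$ ends there. By (6.1), the next $k$ letters form the word $v_w$ prescribed by $\mathcal G_j$ with conditional probability at least $p=p(k)>0$. Each success contributes a different $j$ to $\mathcal N$. Successive conditioning gives
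$$\int(1-c_2)^{\mathcal N}d\nu\le Ce^{-cn}+(1-pc_2)^{\lfloor c_3n\rfloor}.$$
Insert this in (6.3) and take $\epsilon$ small. ∎

## 7. Sums over words

Assume that $\Gamma$ is divergent. To prepare for the converse, we treat the weights of the letters as independent variables.

Fix $k$ large enough that $E_k$ contains $S$, $P$ and $Q$. For $s\in\mathbb C$ and $\mathbf t\in\ell^1(E_k)$, put
$$L_{s,\mathbf t}f(\omega)=\sum_{\alpha\in S}t_\alpha e^{-s(r_\alpha(\omega)-|\alpha|)}f(\alpha\omega).$$
This is a holomorphic family of operators on $\mathcal B$. For $\mathbf t(s)=(e^{-s|\gamma|})_{\gamma\in E_k}$ we have $L_{s,\mathbf t(s)}=L_s$. Near the *base point* $(\delta,\mathbf t(\delta))$, perturbation theory gives a holomorphic leading eigenvalue $\lambda=\lambda(s,\mathbf t)$ and a uniform spectral gap.

Define functionals $Z_n\in\mathcal H^*$, holomorphic in $(s,\mathbf t)$, by
$$Z_n(\Phi)=\sum_{w\in S^n}\operatorname{wt}(w)\Phi(w),\qquad\operatorname{wt}(w)=L_{s,\mathbf t}^{\#w}\mathbf 1_{\Sigma_w}(\omega_0).$$
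When $\mathbf t=\mathbf t(s)$, the weight is $e^{-sr(w)}$.

**Proposition 7.1.**

1. *Near the base point, $\|Z_{n+1}-\lambda Z_n\|\le Ce^{-cn}$.*
2. *Assume nondegeneracy and a gap, and take $\mathbf t=\mathbf t(s)$. Then $1-\lambda$ has a simple zero at $s=\delta$. For each $b_0>0$ there is $\epsilon>0$ such that $\|Z_n\|\le C(2+|b|)^Ce^{-cn}$ for $|\sigma-\delta|\le\epsilon$ and $|b|\ge b_0$.*

*Proof.* We have $\sum_{w\in S^n}|\operatorname{wt}(w)|=L^n_{\sigma,|\mathbf t|}1(\omega_0)\le Ce^{\epsilon'n}$. Here $\epsilon'$ can be made as small as we wish by shrinking the neighbourhood or the strip.

Let $m=\lfloor n/3\rfloor$. In $Z_n$ and $Z_{n+1}$, replace $\Phi(uwv)$ by $\Phi(uv)$, where $u,v\in S^m$. The error is $O(\theta^me^{\epsilon'n}\|\Phi\|)$. For fixed $u,v$,
$$\sum_{w\in S^j}\operatorname{wt}(uwv)=\operatorname{wt}(u)\operatorname{wt}(v)\,L_{s,\mathbf t}^j\big(e^{-s(r_u-r(u))}\big)(v\omega_0).$$
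For bounded $s$, the functions $e^{-s(r_u-r(u))}$ are bounded in $\mathcal B$ by (5.2). So (1) follows from $\|L_{s,\mathbf t}^{j+1}-\lambda L_{s,\mathbf t}^j\|\le Ce^{-cj}$.

The bound in (2) follows in the same way from Proposition 6.1 when $n\ge C\log(2+|b|)$. For smaller $n$ it follows from the trivial bound. Finally, $r_\alpha\ge1$ gives $\lambda\le e^{\delta-s}$ for real $s>\delta$, so the zero is simple. ∎

Call a function of real $s>\delta$ *tame* if, near $\delta$, it equals $A(s,\mathbf t(s))$ with $A$ holomorphic near the base point. If there is a gap, tame functions extend holomorphically across $\delta$.

Suppose $\Phi\in\mathcal H$ depends holomorphically on $(s,\mathbf t)$. Then Proposition 7.1(1) shows that
$$(1-\lambda)\sum_{n\ge0}Z_n(\Phi)=Z_0(\Phi)+\sum_{n\ge0}(Z_{n+1}-\lambda Z_n)(\Phi)\quad\text{is tame.}\tag{7.1}$$

## 8. Counting and mixing

The tameness assertions in this section use only divergence. The asymptotic conclusions assume nondegeneracy and a gap. Together with Lemma 5.1, they prove that (a) implies (b), (c) and (d) in Theorem A.

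We use a standard Tauberian lemma.

**Lemma 8.1.** *Let $\mu$ be a measure on a half-line whose Laplace transform converges absolutely for $\Re z>0$. Suppose $\hat\mu(z)-c/z$ extends holomorphically to $|\Re z|\le\epsilon$ with polynomial growth.*

1. *If $\mu=\mathsf C(t)\,dt$ with $\mathsf C$ Lipschitz, then $\mathsf C(t)=c+O(e^{-\epsilon't})$.*
2. *If $\mu\ge0$, then $\int^Te^{\delta t}d\mu=(c/\delta)e^{\delta T}+O(e^{(\delta-\epsilon')T})$.*

*Here $\epsilon'>0$ depends only on $\epsilon$, $\delta$ and the degree of growth.*

*Proof.* Convolve $\mu$ with a smooth probability density supported in $[-\eta,\eta]$. Laplace inversion and a contour shift show that the convolution equals $c+O(\eta^{-C}e^{-\epsilon t})$. The Lipschitz bound, or positivity, removes the smoothing at cost $O(\eta)$, or $O(\eta e^{\delta T})$. Take $\eta$ exponentially small, with a small exponent. ∎

### Orbits

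For $p\in P$ and $q\in Q$,
$$|pwq|-|p|-|w|-|q|=\sum_i\psi_i\log\frac{\|\rho_i(p)\hat A_i(w)\rho_i(q)\|}{\|\rho_i(p)\|\,\|\rho_i(q)\|}.$$
The ratios are $\asymp1$ by (L2), since $p$ and $pw$ are gates of $(o,pwqo)$. They are uniformly Lipschitz in $\hat A_i(w)$. By (5.1), the functions $\Psi_{p,q}(w)=|pwq|-|p|-r(w)-|q|$ are therefore bounded in $\mathcal H$.

By Proposition 3.3(2), with $\mathbf t=\mathbf t(s)$,
$$\sum_{\gamma\in\Gamma}e^{-s|\gamma|}=\sum_{\gamma\in E_0}t_\gamma+\sum_{n\ge0}Z_n(\Phi),\qquad\Phi=\sum_{p,q}t_pt_qe^{-s\Psi_{p,q}}.$$
By (7.1),
$$(1-\lambda)\sum_{\gamma\in\Gamma}e^{-s|\gamma|}\quad\text{is tame.}\tag{8.1}$$

Given a gap, $\|\Phi\|_{\mathcal H}=O(1+|b|)$ in a strip around $\Re s=\delta$. By Proposition 7.1, the Poincaré series continues to such a strip with polynomial growth and at most a simple pole at $\delta$. Divergence makes the residue positive. Lemma 8.1 gives
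$$\#\{\gamma:|\gamma|\le T\}=ce^{\delta T}+O(e^{(\delta-\epsilon)T}).$$

### Closed geodesics

Let $K\supset B(o,1)$ be compact. Let $\mathcal P$ contain one representative of each primitive rank-one conjugacy class whose closed geodesic meets the image of $K$. Choose the representatives so that their axes meet $K$.

By (L2), $|\gamma|=\ell(\gamma)+O(1)$ on $\mathcal P$. By (3.1) and (3.2), the representatives whose axes have no gate lie in $E_k$, once $k$ is large. Their contribution to $\sum_{\mathcal P}e^{-s\ell(\gamma)}$ is $\sum t_\gamma e^{-s(\ell(\gamma)-|\gamma|)}$. This is tame, and given a gap it converges absolutely beyond $\Re s=\delta$.

For the other representatives, Proposition 3.3(3) gives
$$\sum_\gamma\sum_{j\ge1}\frac{e^{-js\ell(\gamma)}}j=\sum_{n\ge1}\frac{Z_n(\Phi_s)}n,\qquad\Phi_s=e^{-s(\ell-r)}.$$
The terms with $j\ge2$ have a bounded holomorphic sum for $\Re s>2\delta/3$. By Proposition 7.1(1), $Z_n(\Phi_s)=c(s,\mathbf t)\lambda^n+O(e^{-cn})$ near the base point, with $c(s,\mathbf t)$ holomorphic.

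We claim that $c(s,\mathbf t(s))=1$ for real $s>\delta$ near $\delta$. Let $h_s,\nu_s$ be the normalized eigenfunction and eigenmeasure of $L_s$. For $n\ge m$, (5.2) gives
$$Z_n(\Phi_s)=e^{O(\theta^m)}\sum_{u\in S^m}L_s^n\mathbf 1_{\Sigma_u}(uuu\cdots).$$
Divide by $\lambda^n$ and let $n\to\infty$. The summands are $O(\nu_s(\Sigma_u))$, so dominated convergence gives
$$c(s,\mathbf t(s))=e^{O(\theta^m)}\sum_{u\in S^m}\nu_s(\Sigma_u)h_s(uuu\cdots).$$
As $m\to\infty$, this tends to $\nu_s(h_s)=1$, proving the claim. Therefore
$$\sum_{\gamma\in\mathcal P}e^{-s\ell(\gamma)}+\log(1-\lambda)\quad\text{is tame.}\tag{8.2}$$

Given nondegeneracy and a gap, differentiate and apply Proposition 7.1(2) with Cauchy's estimates. We find that $\sum_{\mathcal P}\ell(\gamma)e^{-s\ell(\gamma)}-(s-\delta)^{-1}$ continues to a strip with polynomial growth. Lemma 8.1 and partial summation give
$$\#\{\gamma\in\mathcal P:\ell(\gamma)\le T\}=\operatorname{Li}(e^{\delta T})+O(e^{(\delta-\epsilon)T}).$$

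### Mixing

Take the Hilbert length. We use Blayac's dichotomy [B, Theorem 1.6]. If $\Gamma$ is not divergent, the Sullivan measure is dissipative. If $\Gamma$ is divergent, the Patterson–Sullivan measure $\mu=\mu_o$ is unique up to scale and is carried by regular points, and $m$ is conservative and ergodic.

By (2.1), the Busemann function at a regular point $\xi$ is $\frac12\log(\|X_\xi\|_x/\|X_\xi\|_y)$, where $\|X_\xi\|_x=\|\xi\|_x\phi_\xi(x)$. Normalize by $\|X_\xi\|_o=1$. Then conformality and the definition of $m$ read
$$d\mu(\gamma\eta)=\|\operatorname{Ad}(\gamma)X_\eta\|_o^{-\delta/2}d\mu(\eta),\qquad dm=d\bar m\,dt,\qquad d\bar m=\langle X_\xi,X_\eta\rangle^{-\delta/2}d\mu(\xi)\,d\mu(\eta).$$

For boundary points $\xi\in U^-$ and $\eta\in U^+$, choose lifts with $\phi^+(\xi)=\phi^-(\eta)=1$. Let $v(\xi,\eta)$ be the initial vector of the unit-speed geodesic $u\mapsto e^{-u}\xi+e^u\eta$. These vectors form a cross-section. The following properties hold with $\mu^\pm=\mu$, and they are all that the rest of the argument uses.

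**(M1)** The flow is conservative and ergodic, and $\mu^\pm(U^\pm)>0$.

**(M2)** For $w\in S^*$,
$$w\,v(w^{-1}\xi,\eta)=\varphi^{\tau_w(\xi,\eta)}v(\xi,w\eta),\qquad d\bar m(\xi,w\eta)=e^{-\delta j_w(\xi,\eta)}d\mu^-(\xi)\,d\mu^+(\eta).$$
The functions $\tau_w$ are uniformly Lipschitz, and $\tau_w>2$ for $w\ne1$. As functions of $w$, the quantities $\tau_w-|w|$, $j_w-|w|$, $w\eta$ and $w^{-1}\xi$ are bounded in $\mathcal H$, uniformly in $\xi,\eta$.

**(M3)** Let $f$ be an observable. Uniformly in $u\ge0$, $f(\varphi^{-u}v(\xi,\eta))$ is Lipschitz in $\eta$ and $f(\varphi^uv(\xi,\eta))$ is Lipschitz in $\xi$.

For (M1), north–south dynamics puts $\xi^\pm$ in the support of $\mu$. For (M2), we have
$$\tau_w=\tfrac12\log\big(\phi^-(w\eta)\,\phi^+(w^{-1}\xi)\big),\qquad j_w=\tfrac12\log\langle X_\xi,\operatorname{Ad}(w)X_\eta\rangle.$$
For large $N$, the matrices $X_\xi,X_\eta$ are close to $X_{\xi^-},X_{\xi^+}$. For $w\neq1$, the classes $[w^{\pm1}]$ are close to $[\xi^\pm\otimes\phi^\mp]$ and depend smoothly on $[\operatorname{Ad}w]$. So (M2) follows from (5.1).

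For (M3), if $u\le1$ then $e^{-u}\xi+e^u\eta\ge e^{u-2}(\xi+\eta)$ in the cone order. By (2.1), replacing $\eta$ by $\eta'$ moves this point by $O(\|\eta-\eta'\|)$. The other half is symmetric.

We now compute correlations. Visits of an orbit to the cross-section correspond, in order, to its gates. By (M1), almost every orbit visits it infinitely often in both time directions. Let $\tau^+$ and $\tau^-$ be the times to the next visit and from the previous visit. By (M2), $\tau^\pm=|\alpha|+O(1)$ when the corresponding endpoint lies in $\alpha^{\pm1}U^\pm$. Also
$$\mu^\pm(\alpha^{\pm1}U^\pm)\asymp\bar m(U^-\times\alpha U^+)\asymp e^{-\delta|\alpha|}.\tag{8.3}$$
So, given a gap, the return times have exponential tails and $m$ is finite.

Let $\mathsf C(t)=\int f\cdot g\circ\varphi^t\,dm$. Let $\mathsf C_0(t)$ be the contribution of orbits with no visit during $(0,t]$. Given a gap, $\mathsf C_0$ decays exponentially. Put
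$$f_z=\int_0^{\tau^-}e^{-zu}f(\varphi^{-u}v)\,du,\qquad g_z=\int_0^{\tau^+}e^{-zu}g(\varphi^uv)\,du.$$
Cut all other orbits at their first and last visits. For $\Re z>0$ this gives
$$\hat{\mathsf C}(z)=\hat{\mathsf C}_0(z)+\sum_{w\in S^*}e^{-(\delta+z)r(w)}\Phi_z(w),$$
where
$$\Phi_z(w)=\iint_{U^-\times U^+}e^{-z(\tau_w-r(w))-\delta(j_w-r(w))}f_z(\xi,w\eta)\,g_z(w^{-1}\xi,\eta)\,d\mu^-(\xi)\,d\mu^+(\eta).$$

Suppose $|\Re z|\le\epsilon$, $\xi\in\alpha^{-1}U^-$ and $\eta\in\beta U^+$. By (M2) and (M3), the integrand has $\mathcal H$-norm
$$O\big((1+|z|)\,e^{2\epsilon(|\alpha|+|\beta|)}\|f\|_{\rm Lip}\|g\|_{\rm Lip}\big).$$
For small $\epsilon$ this is integrable, by (8.3) and the gap. Proposition 7.1 and Lemma 8.1 now show that $\mathsf C(t)$ converges with error $O(e^{-\epsilon't}\|f\|_{\rm Lip}\|g\|_{\rm Lip})$. By ergodicity, the limit is $m(f)m(g)/\|m\|$. This proves (d).

We record one consequence that does not use a gap. Take nonnegative compactly supported Lipschitz functions $f,g$ of positive integral. Choose their supports in the open flow boxes of time length $1$ just before and just after the cross-section, respectively. Then $f_z,g_z$ are integrals over $[0,1]$, and $\mathsf C_0(t)=0$ for $t\ge1$. So $\Phi_z$ and $\hat{\mathsf C}_0$ are entire. By (7.1),
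$$(1-\lambda)\,\hat{\mathsf C}(s-\delta)\quad\text{is tame.}\tag{8.4}$$

## 9. Exponential error terms force a gap

Assume (b) for one pair $x,y$, or (c), or (d). Each implies divergence. For (b) this is immediate. For (c), use $|\gamma|=\ell(\gamma)+O(1)$ on $\mathcal P$. For (d), use Poincaré recurrence and Blayac's dichotomy.

In the three cases respectively, let $\mathcal Z(s)$ be
$$\sum_{\gamma\in\Gamma}e^{-s|\gamma|},\qquad\exp\sum_{\gamma\in\mathcal P}e^{-s\ell(\gamma)},\qquad\hat{\mathsf C}(s-\delta),$$
with $\mathsf C$ as in (8.4). The hypothesis implies that $\mathcal Z$ is meromorphic near $\delta$ and has a pole there. By (8.1), (8.2) or (8.4), $(1-\lambda)\mathcal Z=A(s,\mathbf t(s))$ with $A$ holomorphic.

So the holomorphic function $\lambda-1+A/\mathcal Z$ vanishes along $(s,\mathbf t(s))$ for $s>\delta$ near $\delta$. Since $1/\mathcal Z$ vanishes at $\delta$, the $\mathbf t$-differential of this function at the base point is that of $\lambda$, namely
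$$\mathbf u\mapsto\sum_{\alpha\in S}c_\alpha u_\alpha,\qquad c_\alpha=\int e^{-\delta(r_\alpha(\omega)-|\alpha|)}h(\alpha\omega)\,d\nu(\omega)\asymp1.$$
Put $z=\delta-s$ and $\mathbf u(z)=\mathbf t(s)-\mathbf t(\delta)$. For small $z<0$ we obtain
$$f(z):=\sum_{\alpha\in S}c_\alpha e^{-\delta|\alpha|}(e^{z|\alpha|}-1)=c'z+\Psi(z,\mathbf u(z)),\tag{9.1}$$
where $c'$ is a constant and $\Psi$ is holomorphic and vanishes to second order at the origin. By Cauchy's estimates, the multilinear Taylor coefficients of $\Psi$ of order $j$ have norm at most $C^j$.

For $j\ge1$ define the possibly infinite moments
$$f_j=\sum_{\alpha\in S}c_\alpha e^{-\delta|\alpha|}\frac{|\alpha|^j}{j!},\qquad U_j=\sum_{\gamma\in E_k}e^{-\delta|\gamma|}\frac{|\gamma|^j}{j!}.$$
Consider the formal series $\mathsf f=\sum f_jz^j$ and $\mathsf U=\sum U_jz^j$, and write $\preceq$ for coefficientwise comparison. By (4.1), for some integer $C$,
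$$\mathsf U\preceq C\big(e^{Cz}(1+\mathsf f)^C-1\big).\tag{9.2}$$

*The first moments are finite.* By (4.1) and subadditivity of $x\mapsto1-e^{zx}$, we have $\|\mathbf u(z)\|\le C(|z|+|f(z)|)$. With (9.1) this gives $\|\mathbf u\|\le C|z|+C\|\mathbf u\|^2$. Since $\mathbf u(z)\to0$, we get $\|\mathbf u(z)\|=O(|z|)$. By monotone convergence, $U_1$ and $f_1$ are finite.

*All moments are finite.* Suppose they are finite up to order $n\ge1$. Then $\mathbf u(z)=\sum_{j\le n}\mathbf u_jz^j+o(|z|^n)$ in $\ell^1$, with $\|\mathbf u_j\|=U_j$. Since $d\Psi=O(|z|)$ at the points in question,
$$f(z)=c'z+\Psi\Big(z,\sum_{j\le n}\mathbf u_jz^j\Big)+o(|z|^{n+1}).$$
Hence $z^{-n-1}\big(f(z)-\sum_{j\le n}f_jz^j\big)$ has a finite limit as $z\uparrow0$. By the integral form of Taylor's remainder and monotone convergence, this limit is $f_{n+1}$. Thus $f_{n+1}$ is finite and equals the coefficient of $z^{n+1}$ in $\Psi(z,\sum_{j\le n}\mathbf u_jz^j)$. By (9.2), $U_{n+1}$ is finite too.

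*The moment series converges.* The identification of coefficients gives
$$\mathsf f\preceq f_1z+\sum_{j\ge2}C^j(z+\mathsf U)^j.$$
Substituting (9.2), we get $\mathsf f\preceq\Xi(z,\mathsf f)$. Here $\Xi(z,y)$ is a convergent power series with nonnegative coefficients, and $\Xi(0,0)=\partial_y\Xi(0,0)=0$. By the implicit function theorem, $Y=\Xi(z,Y)$ has a convergent solution with $Y(0)=0$. The coefficient of $z^n$ in $\Xi(z,\mathsf f)$ involves only $f_1,\dots,f_{n-1}$, so $\mathsf f\preceq Y$ by induction.

Therefore $\sum_{\alpha\in S}e^{-(\delta-z)|\alpha|}<\infty$ for some $z>0$. Proposition 4.1 gives (a), and Theorem A is proved. ∎

## 10. Proofs of Corollary B and Theorem C

### Corollary B

Suppose $\Gamma$ acts cocompactly on a closed convex subset of $\Omega$. Take a compact $K$ whose translates have this subset as their union. If $\gamma\in\Gamma_K$, connectedness of the segment gives $K\cap\gamma K\neq\emptyset$. So $\Gamma_K$ is finite.

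In the geometrically finite case we use two facts from [CM, Z, BZ]. First, $\Gamma$ acts cocompactly on the convex hull of its limit set minus an invariant family of disjoint open horoballs centred at parabolic points. Second, each maximal parabolic subgroup has exponent less than $\delta$.

Choose a compact $K$ in the convex hull whose translates cover the part outside the horoballs. If $\gamma\in\Gamma_K$ and $K\cap\gamma K=\emptyset$, then the closure of a single horoball meets both $K$ and $\gamma K$. Only finitely many of the closures meet $K$, because the horoballs concerned contain disjoint unit balls near $K$. So $\Gamma_K$ lies in a finite set together with finitely many cosets of parabolic subgroups. This gives a gap.

In both cases every rank-one axis meets $\Gamma K$. Now apply Theorem A. ∎

### Theorem C

For $i\in\Theta$, let $\rho_i$ be Tits' irreducible proximal representation of $\mathsf G$ on $V_i$, whose highest weight is a multiple of the $i$-th fundamental weight. For suitable Euclidean norms and real $\psi_i$,
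$$|\gamma|:=\psi(\kappa(\gamma))=\sum_i\psi_i\log\|\rho_i(\gamma)\|.$$

A relatively $\Theta$-Anosov group [ZZ, CZZ] is relatively hyperbolic, and its Bowditch boundary $\Lambda$ embeds equivariantly in the flag manifold of type $\Theta$. We give $\Lambda$ the induced metric. Each $\xi\in\Lambda$ defines a unit vector $x_i(\xi)$ and a unit covector $y_i(\xi)$, up to sign. They satisfy $y_i(\xi)x_i(\eta)=0$ exactly when $\xi=\eta$, and
$$\gamma_n\to\xi,\quad\gamma_n^{-1}\to\eta\quad\Longrightarrow\quad[\rho_i(\gamma_n)]\to[x_i(\xi)\otimes y_i(\eta)].\tag{10.1}$$

**A rank-one model.** Fix one $i$, and put $x=x_i^2$ and $y=y_i^2$. The span $V\subset\operatorname{Sym}^2V_i$ of $x(\Lambda)$ is irreducible, by Zariski density. Hence
$$\Omega_1=\{v\in\mathbb P(V):y(\xi)v>0\text{ for all }\xi\in\Lambda\}$$
is an invariant properly convex domain. Identify $\Lambda$ with $x(\Lambda)$. Then $\Omega_1$ contains $C=\operatorname{conv}(\Lambda)\setminus\Lambda$. By (10.1), $\gamma_n\to\xi$ implies locally uniform convergence to $\xi$ on $\Omega_1$. In particular, the action is discrete and faithful.

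Fix $p_0\in C$. Let $\Omega$ be the convex hull of the open $\Omega_1$-balls $B(p,e^{-d(p,\Gamma p_0)})$, $p\in C$. These balls accumulate on $\partial\Omega_1$ only in $\Lambda$. Indeed, along a subsequence either their radii tend to zero or they stay at bounded distance from $\Gamma p_0$. Thus $C\subset\Omega$ and $\overline\Omega\subset\Omega_1\cup\Lambda$. By Lemma 2.3, the rank-one elements for $\Omega$ are exactly the loxodromic elements. So §3 applies.

Property (L1) follows from (10.1), and (L3) from positivity of $\psi$ on the limit cone. If (L2) failed along $g_n,h_n$, then by (10.1) a subsequence would satisfy $g_n^{-1}\to\xi$ and $h_n\to\xi$ for the same $\xi$. Segments from $g_n^{-1}K$ to $h_nK$ would then miss $K$, a contradiction. So $|\cdot|$ is a length function.

**The gap.** Let $X$ be a proper geodesic hyperbolic space with boundary $\Lambda$ on which $\Gamma$ acts cusp-uniformly. Fix $o_X\in X$ and a compact set $K_X$ whose translates cover the complement of the horoballs. The endpoint pairs of geodesic lines meeting $K_X$ form a compact set of distinct pairs. Choose a compact $K\subset\Omega$ whose interior meets all the corresponding segments. Every loxodromic axis meets $\Gamma K$.

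Let $\gamma_n\in\Gamma_K$, and suppose a geodesic from $o_X$ to $\gamma_no_X$ meets $g_nK_X$. The sequences $g_n^{-1}$ and $g_n^{-1}\gamma_n$ cannot both tend to infinity. Otherwise they subconverge to one of these pairs. Then every segment from $g_n^{-1}K$ to $g_n^{-1}\gamma_nK$ eventually meets $K$, which is disjoint from both sets. This contradicts $\gamma_n\in\Gamma_K$.

So for $\gamma\in\Gamma_K$, a geodesic from $o_X$ to $\gamma o_X$ lies in one horoball, apart from bounded initial and final pieces. Hence $\Gamma_K$ lies in a finite set together with finitely many cosets of peripheral subgroups. These have $\psi$-exponent less than $\delta$ by [CZZ]. This gives a gap.

**Nondegeneracy.** By Proposition 3.3(4), $\Gamma^+$ is Zariski dense. So $V_i'=V_i$ and $\Delta>0$. Suppose nondegeneracy fails. Exhausting a countable dense set of quadruples by finite sets, we find words $w_n$ with
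$$\operatorname{cr}(\zeta,\zeta';w_n\omega,w_n\omega')/\Delta(w_n)\to0$$
on this dense set. We may assume $w_n\to\infty$. Indeed, if $w_n=w$ infinitely often, then all cross ratios of $w$ vanish, and we can use $w\alpha^n$ instead.

Along a subsequence, $\hat A_i(w_n)$ tends to a positive rank-one matrix $R_i$, so $\Delta(w_n)\to0$. We may also assume that $\psi_i\Lambda^2\hat A_i(w_n)/\Delta(w_n)$ tends to a matrix $B_i$. Not all $B_i$ vanish. By (5.3) and continuity, every quadruple satisfies
$$\sum_i\frac{(y_i\wedge y_i')\,B_i\,(x_i\wedge x_i')}{(y_iR_ix_i')(y_i'R_ix_i)}=0.$$

Fix $\zeta,\zeta',\omega'$, and take $\omega=g\omega'$ with $g\in\Gamma^+$. The $i$-th term extends to a rational function $f_i(g)$ on the complexified group $\mathsf G_{\mathbb C}$, and $\sum f_i=0$ by Zariski density. Each $f_i$ is right-invariant under the stabilizer $\mathsf P_i$ of the line through $x_i'$. The $\mathsf P_i$ are the complexifications of distinct maximal real parabolic subgroups, so any two of them generate $\mathsf G_{\mathbb C}$.

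If $f_i$ were nonconstant, it would have a pole, because $\mathsf G_{\mathbb C}/\mathsf P_i$ is projective. A component of its polar divisor would also be a polar component of some other $f_j$. This component would be invariant under the connected groups $\mathsf P_i$ and $\mathsf P_j$, which is impossible. So $f_i\equiv f_i(1)=0$. Since the vectors $x_i,x_i'$ and the covectors $y_i,y_i'$ range over spanning sets, all $B_i$ vanish. This contradiction proves nondegeneracy.

The counting results of §8 now give parts (1) and (2).

**Mixing.** Put
$$\beta(\gamma,\eta)=\sum_i\psi_i\log\|\rho_i(\gamma)x_i(\eta)\|,\qquad\bar\beta(\gamma,\xi)=\sum_i\psi_i\log\|y_i(\xi)\rho_i(\gamma)^{-1}\|,$$
and $G(\xi,\eta)=\sum_i\psi_i\log|y_i(\xi)x_i(\eta)|$. Then
$$\beta(\gamma,\eta)+\bar\beta(\gamma,\xi)=G(\xi,\eta)-G(\gamma\xi,\gamma\eta).\tag{10.2}$$

Let $\Lambda^{(2)}$ be the set of distinct pairs. The translation flow is translation in $t$ on the quotient of $\Lambda^{(2)}\times\mathbb R$ by the action $\gamma(\xi,\eta,t)=(\gamma\xi,\gamma\eta,t+\beta(\gamma,\eta))$. Its Bowen–Margulis–Sullivan measure is $e^{-\delta G}d\mu^-d\mu^+dt$, where $\mu^+$ and $\mu^-$ are the $\delta$-conformal measures for $\beta$ and $\bar\beta$. The observables are the sums $f=\sum_\gamma\tilde f\circ\gamma$, with $\tilde f$ Lipschitz and compactly supported.

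By [BCZZ1], the action is proper, and divergence implies that the flow is conservative and ergodic. The measures $\mu^\pm$ have full support. This is (M1).

Take $v(\xi,\eta)=(\xi,\eta,0)$. Then
$$\tau_w=\beta(w,\eta),\qquad j_w=\sum_i\psi_i\log|y_i(\xi)A_i(w)x_i(\eta)|.$$
For large $N$, the vectors $x_i(\eta)$ and $y_i(\xi)$ are uniformly positive, up to sign, when $\eta\in U^+$ and $\xi\in U^-$. So (M2) follows from (5.1).

For (M3), suppose $\gamma(\xi,\eta,-u)\in\operatorname{supp}\tilde f$ with $u\ge0$, $\xi\in U^-$ and $\eta\in U^+$. Then $\beta(\gamma,\eta)\ge-C$, and (10.2) gives $\bar\beta(\gamma,\xi)\le C$. The inverses of such elements $\gamma$ cannot accumulate in $\overline{U^+}$. If they did, (10.1) would give $\bar\beta(\gamma,\xi)=|\gamma^{-1}|+O(1)\to\infty$.

By (10.1) again, $\|\rho_i(\gamma)x_i(\eta')\|\asymp\|\rho_i(\gamma)\|$ for all $\eta'\in U^+\cap\Lambda$. So $\eta'\mapsto(\gamma\eta',\beta(\gamma,\eta'))$ is uniformly Lipschitz there. By properness, boundedly many $\gamma$ contribute to $f$ at any point. This proves the first half of (M3), and the second half is symmetric.

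The mixing argument of §8 now gives part (3). ∎
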